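\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\E{\mathbb{E}}
\newcommand\F{\mathcal{F}}
\newcommand\eps{\varepsilon}
\newcommand\Lip{\operatorname{Lip}}

\begin{document}

\title[Finite cotype does not obstruct coarse embeddings]{Failure of finite cotype as an obstruction to coarse and uniform embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,d)$ be a metric space, let $0<\alpha<1$, and let $\F(M,d^\alpha)$ be the Lipschitz-free space over the snowflake $(M,d^\alpha)$. We show that this Banach space always has cotype
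$$q=\frac{2}{1-\alpha}.$$
Hence, for each $q>2$, every metric space embeds coarsely and uniformly into a Banach space of cotype $q$, and the sharp metric cotype problem of Mendel and Naor has a negative answer. The relation between $\alpha$ and $q$ is optimal among all Banach targets. We also construct a space of cotype $2$ that coarsely contains every sequence of finite connected graphs of bounded degree. This disproves the conjecture of Mendel and Naor that each space of finite cotype admits a sequence of expanders. The construction resembles the scheme of time delays and successive gluings that Ornstein and Tao used to disprove $L^1$ ergodic theorems, with a Riesz product supplying the gluing.
\end{abstract}

\maketitle

\section{Introduction}

All Banach spaces in this paper are real. Write $\Omega_k:=\{-1,1\}^k$, and let $\E$ denote the average over $\eps=(\eps_1,\dots,\eps_k)\in\Omega_k$. A Banach space $X$ has \emph{cotype} $q\in[2,\infty)$ with constant $C$ if
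\begin{equation}\label{cotype}
\Big(\sum_{j=1}^k\|x_j\|^q\Big)^{1/q}\le C\,\E\Big\|\sum_{j=1}^k\eps_jx_j\Big\|
\end{equation}
for all $k$ and all $x_1,\dots,x_k\in X$. (By Kahane's inequality, using a higher moment on the right only changes $C$.) By theorems of Maurey and Pisier, $X$ has some finite cotype exactly when it does not contain the spaces $\ell_\infty^n$ uniformly, and has \emph{nontrivial type} exactly when it does not contain the spaces $\ell_1^n$ uniformly.

Suppose that a map $F$ from a metric space $(M,d)$ to $X$ obeys
$$\omega_-(d(x,y))\le\|F(x)-F(y)\|\le\omega_+(d(x,y))$$
for some non-decreasing $\omega_\pm\colon[0,\infty)\to[0,\infty]$. It is a \emph{coarse embedding} if $\omega_+$ is finite and $\omega_-(t)\to\infty$ as $t\to\infty$. It is a \emph{uniform embedding} if $\omega_-(t)>0$ for $t>0$ and $\omega_+(t)\to0$ as $t\to0$. For a sequence of metric spaces, one requires the same $\omega_\pm$ to work for each member. For $0<\alpha<1$, the space $(M,d^\alpha)$ is the \emph{$\alpha$-snowflake} of $M$. A bi-Lipschitz embedding of a snowflake of $M$ is both a coarse and a uniform embedding of $M$.

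There are two standard ways to rule out such embeddings. The first is the \emph{metric cotype inequality}
\begin{equation}\label{mc}
\sum_{j=1}^n\E_x\Big\|F\Big(x+\frac m2e_j\Big)-F(x)\Big\|^q\le\Gamma^qm^q\,\E_{x,\sigma}\|F(x+\sigma)-F(x)\|^q
\end{equation}
for all $F\colon\Z_m^n\to X$. Here $m$ is even, and $x\in\Z_m^n$ and $\sigma\in\{-1,0,1\}^n$ are uniformly distributed. Mendel and Naor \cite{mn08} proved that $X$ has cotype $q$ if and only if there is a $\Gamma$ such that, for each $n$, \eqref{mc} holds for some $m$. If one can take $m=O(n^{1/q})$, then $X$ is said to have \emph{sharp metric cotype} $q$.

The second way is to find a sequence of \emph{$X$-expanders}. These are finite connected graphs $(V_n,E_n)$ of bounded degree with $|V_n|\to\infty$ such that, for some $0<p,\gamma<\infty$, one has
\begin{equation}\label{poin}
\frac1{|V_n|^2}\sum_{x,y\in V_n}\|F(x)-F(y)\|^p\le\frac{\gamma}{|E_n|}\sum_{\{x,y\}\in E_n}\|F(x)-F(y)\|^p
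\end{equation}
for all $n$ and all $F\colon V_n\to X$. Both methods succeed in the presence of type, by work of Mendel and Naor \cite{mn08}, \cite{mn14} and Lafforgue \cite{laf}:

\begin{theorem}[Spaces of nontrivial type]\label{known}
Let $X$ have nontrivial type and cotype $q$. Then $X$ has sharp metric cotype $q$, and any Banach space that embeds coarsely or uniformly into $X$ has cotype $q'$ for all $q'>q$. Furthermore, there exists a sequence of $X$-expanders.
\end{theorem}

The problem of removing the type hypothesis from the first two assertions was raised in \cite{mn08}; see \cite{ann}, \cite{emn} for further discussion. The best general bound that we know of is $m=O(n^{1+1/q})$, due to Giladi, Mendel and Naor \cite{gmn}. It leaves open whether a space of finite cotype can coarsely contain every separable metric space.

As for the last assertion, it is conjectured in \cite[\S1.1]{mn14} that $X$-expanders exist whenever $X$ has finite cotype. A stronger form of the question, attributed in \cite{adtt} to Pisier and to Mendel and Naor, asks whether every classical expander sequence will do. This is known for Banach lattices of finite cotype and for some other classes \cite{ozawa}, \cite{pisier}, with recent quantitative bounds in \cite{adtt}, \cite{pol}. The general case is listed as open in \cite{adtt}, \cite{braga}.

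We show that none of the assertions of Theorem \ref{known} survives without the type hypothesis. Given a metric space $(M,\rho)$, the \emph{Lipschitz-free space} $\F(M,\rho)$ is the completion of the space of finitely supported signed measures $\mu$ on $M$ of total mass zero under the norm
$$\|\mu\|:=\sup\{\langle f,\mu\rangle: f\colon M\to\R\text{ is $1$-Lipschitz for }\rho\}.$$
For any base point $o$, the map $x\mapsto\delta_x-\delta_o$ embeds $(M,\rho)$ isometrically into $\F(M,\rho)$.

\begin{theorem}[Counterexample]\label{main}
Let $(M,d)$ be any metric space and let $0<\alpha<1$. Then $\F(M,d^\alpha)$ has cotype $\frac2{1-\alpha}$ with constant at most $\frac{14}{\alpha(1-\alpha)}$. In particular, for each $q>2$, the space $M$ embeds coarsely and uniformly into a Banach space of cotype $q$.
\end{theorem}

For graphs one can reach cotype $2$, at the price of replacing the power by a logarithm.

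\begin{theorem}[Counterexample of cotype two]\label{graph}
Let $(V,d)$ be a connected graph, finite or infinite, with its path metric. Suppose that all degrees are at most $\Delta$, where $\Delta\ge2$. Then $\F(V,\log(1+d))$ has cotype $2$ with constant $O(\sqrt{\log\Delta})$.
\end{theorem}

\begin{corollary}\label{cor}\leavevmode
\begin{itemize}
\item[(a)] For each $q>2$ there is a separable Banach space $X_q$ of cotype $q$ that isometrically contains the $(1-\frac2q)$-snowflake of every separable metric space. In $X_q$, the inequality \eqref{mc} forces $m\ge(2\Gamma)^{-q/2}\sqrt n$. Moreover, $X_q$ does not have sharp metric cotype $r$ for any $r<\infty$.
\item[(b)] There is a separable Banach space $Y$ of cotype $2$ into which every sequence of finite connected graphs of bounded degree embeds coarsely. There are no $Y$-expanders.
\item[(c)] Every finitely generated group has a metrically proper action by affine isometries on a Banach space of cotype $2$.
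\end{itemize}
\end{corollary}

Part (b) applies in particular to the super-expanders of \cite{laf}, \cite{mn14}, which embed coarsely into no space of nontrivial type. In connection with (c), see \cite{gvz} for recent work on $L_1$ actions in the presence of property A.

No other choice of Banach space improves the exponent in Theorem \ref{main}:

\begin{theorem}[Sharpness]\label{sharp}
Let $X$ be a Banach space of cotype $q$.
\begin{itemize}
\item[(a)] If $0<\alpha<1$ and the $\alpha$-snowflake of $c_0$ has a bi-Lipschitz embedding into $X$, then $q\ge\frac2{1-\alpha}$.
\item[(b)] If $c_0$ embeds uniformly into $X$, then $q>2$.
\end{itemize}
\end{theorem}

Two endpoint questions are not settled here. We do not know whether $c_0$ embeds coarsely into a space of cotype exactly $2$, or whether cotype $2$ implies sharp metric cotype $2$.

The closest precedents for Theorem \ref{main} are due to Kalton \cite{kalton} and to Andoni, Naor and Neiman \cite{ann}. Kalton studied free spaces over snowflakes and proved that they have the Schur property. Andoni, Naor and Neiman proved that the Wasserstein space $\mathcal P_p(\R^3)$, $p>1$, contains the $1/p$-snowflakes of all finite metric spaces with distortion close to $1$. The latter target is not a Banach space.

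Our argument has a formal resemblance to Tao's counterexample \cite{tao} to the $L^1$ ergodic theorem for the free group, which adapts a construction of Ornstein \cite{ornstein}. In that work each component of a function is realised as an ``ancient'' flow, defined at all positive and negative times, so that it can be given any time delay. Components are then combined by repeatedly passing to two weakly coupled copies of the probability space, and a delayed component can be inserted with smaller amplitude.

Here the components are the H\"older functions that norm the vectors $x_j$ in \eqref{cotype}, and time is the logarithm of a length scale. Delaying a component lowers its amplitude and raises its Lipschitz constant. We insert the components one at a time, doubling the probability space at each step, in such a way that amplitudes accumulate in $\ell_2$ while Lipschitz constants accumulate in $\ell_1$. Each delay is chosen to make these two costs equal, and this produces the exponent $\frac2{1-\alpha}$.

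It is this scheme that resembles the one in \cite{tao}. No Markov operator appears below, and the individual estimates come from elsewhere. The flows are built by the standard infimal convolution. The gluing, once unwound, is the complex Riesz product of Salem and Zygmund \cite{sz}. Truncation arguments for random series in real interpolation spaces go back to Pisier and Xu \cite{px}. Theorem \ref{graph} uses a procedure of truncating and iterating that is familiar from proofs of Khintchine-type inequalities such as \cite{hm}. Theorem \ref{sharp} uses a continuous version of the smoothing method of \cite{mn08}, \cite{gmn}.

\section{Initial reductions}

We first deduce Corollary \ref{cor} from Theorems \ref{main} and \ref{graph}.

For (a), put $\alpha:=1-\frac2q$ and let $X_q$ be the free space over the $\alpha$-snowflake of $C[0,1]$. This space is separable and has cotype $q$. It contains the required snowflakes because every separable metric space embeds isometrically into $C[0,1]$. Give $\Z_m^n$ the $\ell_\infty$ product of the cycle metrics, and let $F$ be an isometric embedding of its $\alpha$-snowflake into $X_q$. If \eqref{mc} holds with $q$ replaced by an exponent $r$, then $n(m/2)^{\alpha r}\le\Gamma^rm^r$, and so
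$$m\ge(2\Gamma)^{-q/2}\,n^{q/(2r)}.$$
The case $r=q$ is the stated bound. Since $q>2$, the estimate also excludes $m=O(n^{1/r})$ for every $r$.

For (b), let $Y$ be the $\ell_1$-sum of the spaces $\F(V,\log(1+d))$ over the countably many finite connected graphs with degrees at most $3$. By Minkowski's inequality, \eqref{cotype} passes to $\ell_1$-sums with the same constant, so $Y$ has cotype $2$.

Now take a finite connected graph with degrees at most $\Delta$. Replace each vertex by a path on $\Delta$ vertices, and attach the original edges to distinct vertices of these paths. The new graph has degrees at most $3$. If we represent each old vertex by one vertex of its path, the new distance $d'$ obeys $d\le d'\le2\Delta d$. We obtain a map $F$ into $Y$ with
$$\log(1+d(x,y))\le\|F(x)-F(y)\|\le\log(1+2\Delta d(x,y)),$$
which gives the coarse embeddings. For these maps the right-hand side of \eqref{poin} stays bounded. The left-hand side tends to infinity with $|V_n|$, because balls of a fixed radius have bounded cardinality.

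For (c), apply Theorem \ref{graph} to a Cayley graph, and let the group act by $g\cdot\mu:=g_*\mu+\delta_g-\delta_1$. This is an action by affine isometries, and $\|g\cdot0\|=\log(1+|g|)$.

We now turn to the cotype estimates, which we prove in dual form. Let $1<p\le2$. We say that a metric space $(M,\rho)$ has the \emph{lifting property} $L(p,C)$ if the following holds. Whenever $f_1,\dots,f_k\colon M\to\R$ are $1$-Lipschitz and $a_1,\dots,a_k>0$ satisfy $\sum_ja_j^p=1$, there is a function $h\colon\Omega_k\times M\to\R$ such that each $h(\eps,\cdot)$ is $C$-Lipschitz, and
\begin{equation}\label{lift}
\E\,\eps_jh(\eps,\cdot)-a_jf_j\quad\text{is constant on $M$ for each }j.
\end{equation}

\begin{lemma}[Duality]\label{dual}
Suppose that each finite subset of $(M,\rho)$ lies in a subset of $M$ with the property $L(p,C)$. Then $\F(M,\rho)$ has cotype $q:=p/(p-1)$ with constant $C$.
\end{lemma}

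\begin{proof}
By density, it is enough to check \eqref{cotype} for nonzero finitely supported $\mu_1,\dots,\mu_k$. Let $S$ be a subset with the property $L(p,C)$ that contains their supports. By McShane's theorem, real Lipschitz functions extend from any subset of $M$ to $M$ with the same constant. Hence the norm of a finitely supported measure can be computed on any set containing its support, and the supremum defining it is attained.

Choose $1$-Lipschitz functions $f_j$ on $S$ with $\langle f_j,\mu_j\rangle=\|\mu_j\|$. Choose $a_j>0$ with $\sum_ja_j^p=1$ and $\sum_ja_j\|\mu_j\|=(\sum_j\|\mu_j\|^q)^{1/q}$, and let $h$ be as in \eqref{lift}. Each $\mu_j$ annihilates constants, so
$$\sum_ja_j\|\mu_j\|=\E\Big\langle h(\eps,\cdot),\sum_j\eps_j\mu_j\Big\rangle\le C\,\E\Big\|\sum_j\eps_j\mu_j\Big\|,$$
which is \eqref{cotype}.
\end{proof}

The exponent conjugate to $\frac2{1-\alpha}$ is $\frac2{1+\alpha}$. Theorem \ref{main} is therefore a consequence of the following statement.

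\begin{theorem}[Quantitative lifting]\label{main-2}
Let $(M,d)$ be a finite metric space and let $0<\alpha<1$. Then $(M,d^\alpha)$ has the property $L\big(\frac2{1+\alpha},\frac{14}{\alpha(1-\alpha)}\big)$.
\end{theorem}

Until the end of Section \ref{glue}, we fix $M$ and $\alpha$ as in this theorem, write $p:=\frac2{1+\alpha}$, and use $\Lip$ for Lipschitz constants with respect to the original metric $d$. Call $f\colon M\to\R$ \emph{normalised} if $\min f=0$ and $|f(x)-f(y)|\le d(x,y)^\alpha$ for all $x,y$. Since constants do not matter in \eqref{lift}, we may take the $f_j$ to be normalised.

We will build $h$ by induction on the number of components, and the induction has to keep track of each length scale $2^n$ separately. For $k\ge0$, consider the following statement, in which $\Omega_0$ is a single point.

\begin{claim}[$P(k)$]\label{clam}
Let $f_1,\dots,f_k$ be normalised, let $a_1,\dots,a_k>0$, and put $\theta:=\sum_ja_j^p$. Then there are functions $H_n\colon\Omega_k\times M\to\C$, $n\in\Z$, with the following properties.
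\begin{itemize}
\item[(i)] (Mean) $\E H_n(\eps,x)=1$ for all $n,x$.
\item[(ii)] (Amplitude) $|H_n(\eps,x)|\le e^{\theta/2}$ for all $n,\eps,x$.
\item[(iii)] (Regularity) $\Lip H_n(\eps,\cdot)\le\theta e^{\theta/2}2^{-n}$ for all $n,\eps$.
\item[(iv)] (Reconstruction) For all $j,x$, one has the absolutely convergent expansion
$$\sum_{n\in\Z}2^{1+\alpha n}\,\E\,\eps_jH_n(\eps,x)=i\,a_jf_j(x).$$
\end{itemize}
\end{claim}

Suppose that $P(k)$ holds, and apply it with $\theta=1$. Let $x,y\in M$ be at distance $r>0$. We use (ii) when $2^n\le r$ and (iii) when $2^n>r$, to get
\begin{align*}
\sum_{n\in\Z}2^{1+\alpha n}|H_n(\eps,x)-H_n(\eps,y)|
&\le4\sqrt e\sum_{2^n\le r}2^{\alpha n}+2\sqrt e\,r\sum_{2^n>r}2^{(\alpha-1)n}\\
&\le\Big(\frac{4\sqrt e}{1-2^{-\alpha}}+\frac{2\sqrt e}{1-2^{\alpha-1}}\Big)r^\alpha\\
&\le\frac{14}{\alpha(1-\alpha)}r^\alpha.
\end{align*}
The last line uses $1-2^{-s}\ge s/2$ for $0\le s\le1$, and $8\sqrt e<14$. Fix $o\in M$ and set
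$$h(\eps,x):=\sum_{n\in\Z}2^{1+\alpha n}\operatorname{Im}\big(H_n(\eps,x)-H_n(\eps,o)\big).$$
The preceding estimate shows that this series converges absolutely, and that $h(\eps,\cdot)$ has the required Lipschitz constant for $d^\alpha$. Property (iv) gives \eqref{lift}. So Theorem \ref{main-2} will follow once $P(k)$ is known for all $k$.

The claim $P(0)$ holds with $H_n:=1$. The induction rests on the next two results. The first turns a single component into an ancient flow, and is used in the proof of the second.

\begin{theorem}[Initial construction]\label{initial}
For each normalised $f$ there are functions $\phi_t\colon M\to\R$, $t\in\R$, with
\begin{equation}\label{flow}
0\le\phi_t\le2^{1+\alpha t},\qquad\Lip\phi_t\le2^{1+(\alpha-1)t},
\end{equation}
such that for every delay $D\in\R$ one has
\begin{equation}\label{sum}
\sum_{n\in\Z}\phi_{n-D}=f.
\end{equation}
\end{theorem}

\begin{theorem}[Iteration step]\label{iterate}
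For every $k\ge0$, $P(k)$ implies $P(k+1)$.
\end{theorem}

We prove these in Sections \ref{init-sec} and \ref{glue}. Theorems \ref{graph} and \ref{sharp} are proved in Sections \ref{graph-sec} and \ref{sharp-sec}.

\section{The initial construction}\label{init-sec}

To prove Theorem \ref{initial}, we regularise $f$ at the length scale $2^t$ by setting
$$u_t(x):=\min_{y\in M}\big(f(y)+2^{(\alpha-1)t}d(x,y)\big).$$
This is a minimum of $2^{(\alpha-1)t}$-Lipschitz functions of $x$, so
\begin{equation}\label{ulip}
\Lip u_t\le2^{(\alpha-1)t}.
\end{equation}
The function $u_t$ is non-increasing in $t$, and the choice $y=x$ shows that $u_t\le f$. The H\"older bound on $f$ then gives
\begin{equation}\label{uapp}
0\le f-u_t\le\sup_{r\ge0}\big(r^\alpha-2^{(\alpha-1)t}r\big)\le2^{\alpha t},
\end{equation}
since the expression in parentheses is non-positive for $r\ge2^t$. In particular, $u_t\to f$ as $t\to-\infty$. Taking $y$ to be a zero of $f$, we also have
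$$0\le u_t\le2^{(\alpha-1)t}\operatorname{diam}M,$$
so $u_t\to0$ as $t\to+\infty$.

Now define $\phi_t:=u_t-u_{t+1}$. By \eqref{uapp},
$$0\le\phi_t\le f-u_{t+1}\le2^{\alpha(t+1)}\le2^{1+\alpha t}.$$
The Lipschitz bound in \eqref{flow} follows from \eqref{ulip}. The series in \eqref{sum} telescopes, and the two limits above show that its sum is $f$. This proves Theorem \ref{initial}.

\section{The iteration step}\label{glue}

We turn to Theorem \ref{iterate}. Let $f_1,\dots,f_{k+1}$ be normalised and let $a_1,\dots,a_{k+1}>0$. Let $H_n$ be the functions that $P(k)$ provides for the first $k$ components. Write
$$\theta:=\sum_{j=1}^ka_j^p,\qquad a:=a_{k+1},\qquad\kappa:=a^p,$$
so that $a=\kappa^{(1+\alpha)/2}$. We need functions $H'_n$ on $\Omega_{k+1}\times M$ that obey (i)--(iv) with $\theta+\kappa$ in place of $\theta$.

Let $\phi_t$ be the flow associated to $f_{k+1}$ by Theorem \ref{initial}. For a delay $D$ to be chosen, put
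$$g_n:=2^{-1-\alpha n}\,a\,\phi_{n-D}.$$
By \eqref{flow},
$$|g_n|\le a2^{-\alpha D},\qquad\Lip g_n\le a2^{(1-\alpha)D}2^{-n}.$$
The gluing below will cost $\|g_n\|_\infty^2$ in (ii) and $2^n\Lip g_n$ in (iii). A longer delay lowers the first cost and raises the second. Our bounds for the two agree when $2^D=\kappa^{1/2}$, and we make this choice. Thus heavier components are delayed relative to lighter ones. (The value of $D$ may be negative, which is harmless as the flow is defined at all times.) We now have
\begin{equation}\label{balanced}
|g_n|\le\kappa^{1/2},\qquad\Lip g_n\le\kappa2^{-n}.
\end{equation}

View $\Omega_{k+1}=\Omega_k\times\{-1,1\}$ as two copies of $\Omega_k$. We place $H_n$ on both copies and perturb it in opposite directions:
$$H'_n\big((\eps,\pm1),x\big):=H_n(\eps,x)\big(1\pm i\,g_n(x)\big).$$

Averaging $H'_n$ over the two copies returns $H_n$. This gives (i), and also (iv) for $j\le k$. For the new component, property (i) of $H_n$ gives
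$$\E\,\eps_{k+1}H'_n=i\,g_n\,\E H_n=i\,g_n.$$
By \eqref{sum}, we have $\sum_n2^{1+\alpha n}g_n=af_{k+1}$, and the terms of this series are non-negative. So (iv) holds for $j=k+1$ as well.

Since $g_n$ is real, \eqref{balanced} implies
$$|1\pm ig_n|\le(1+\kappa)^{1/2}\le e^{\kappa/2}.$$
Hence $|H'_n|\le e^{(\theta+\kappa)/2}$, which is (ii). Finally, we apply the product rule $\Lip(uv)\le\|v\|_\infty\Lip u+\|u\|_\infty\Lip v$ and \eqref{balanced}. For each fixed choice of signs this gives
$$\Lip H'_n\le e^{\kappa/2}\theta e^{\theta/2}2^{-n}+e^{\theta/2}\kappa2^{-n}\le(\theta+\kappa)e^{(\theta+\kappa)/2}2^{-n},$$
which is (iii). This establishes Theorem \ref{iterate}, and with it Theorems \ref{main-2} and \ref{main}.

\section{Graphs of bounded degree}\label{graph-sec}

In this section we prove Theorem \ref{graph}. By Lemma \ref{dual}, it suffices to show that $(V,\log(1+d))$ has the property $L(2,48K)$, where
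$$K:=12+2\sqrt{\log\Delta}.$$
Here $\log$ is the natural logarithm. Lipschitz constants refer to the path metric $d$, so they can be checked on edges.

The degree bound allows us to combine any number of components at scale $s$ into a function at scale about $\sqrt s$. For $s\ge1$ and $g\colon V\to\R^k$, where $\R^k$ has the Euclidean norm, define
$$\|g\|_{(s)}:=\max\Big(\sup_x|g(x)|,\ s\Lip g\Big).$$

\begin{proposition}[Lifting at one scale]\label{one}
If $\|g\|_{(s)}\le1$, then there is $h\colon\Omega_k\times V\to\R$ such that
$$|h|\le12,\qquad\Lip h(\eps,\cdot)\le\frac{2K}{\sqrt s},\qquad\E\,\eps h(\eps,\cdot)=g.$$
\end{proposition}

\begin{proof}
It is enough to find $h$ with
\begin{equation}\label{half}
|h|\le6,\qquad\Lip h(\eps,\cdot)\le\frac K{\sqrt s},\qquad\|g-\E\,\eps h\|_{(s)}\le\frac12.
\end{equation}
Indeed, we can then apply the same statement to twice the error, repeat, and sum a geometric series.

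We suppress the variable $\eps$ and write $\|\cdot\|_r$ for the norm of $L^r(\Omega_k)$. We will use the standard bounds
$$\mathbb P(|\langle\eps,v\rangle|>t)\le2e^{-t^2/(2|v|^2)},\qquad\E\langle\eps,v\rangle^4\le3|v|^4.$$
Put
$$G(x):=\langle\eps,g(x)\rangle,\qquad T(x):=\max(-6,\min(G(x),6)),$$
and define
$$h(x):=\inf_{y\in V}\Big(T(y)+\frac K{\sqrt s}d(x,y)\Big).$$
Then $-6\le h\le T\le6$, and $h$ is $K/\sqrt s$-Lipschitz. It remains to prove the last bound in \eqref{half}.

We first estimate $R:=G-T$. Let $x,y$ be adjacent. We have $|R(x)|\le|G(x)|$ and $|R(x)-R(y)|\le|G(x)-G(y)|$. Both $R(x)$ and $R(y)$ vanish outside an event of probability at most $4e^{-18}$. Since $(12e^{-18})^{1/4}<\frac14$, H\"older's inequality and the fourth moment bound give
\begin{equation}\label{trunc}
\|R(x)\|_2\le\frac14,\qquad\|R(x)-R(y)\|_2\le\frac1{4s}.
\end{equation}

Next we estimate $T-h$. If $h(x)\ne T(x)$, then some $y\ne x$ satisfies
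$$\frac K{\sqrt s}d(x,y)<T(x)-T(y)\le\min\big(12,|G(x)-G(y)|\big).$$
As $K\ge12$, this forces $d(x,y)\le s$, which leaves at most $\Delta^{s+1}\le\Delta^{2s}$ choices of $y$. For each of them $|g(x)-g(y)|\le d(x,y)/s$, so the displayed event has probability at most $2e^{-K^2s/2}$. Since $K^2/2\ge72+2\log\Delta$, the union bound gives
$$\mathbb P(h(x)\ne T(x))\le2e^{-72s}\le(100s)^{-2}.$$
Together with $|T-h|\le12$, this yields
\begin{equation}\label{reg}
\|T(x)-h(x)\|_2\le\frac1{8s}.
\end{equation}

The error $w:=g-\E\,\eps h$ is equal to $\E\,\eps(G-h)$. By Bessel's inequality, \eqref{trunc} and \eqref{reg},
$$|w(x)|\le\frac14+\frac1{8s}\le\frac12,\qquad|w(x)-w(y)|\le\frac1{4s}+\frac2{8s}=\frac1{2s}$$
for adjacent $x,y$. This proves \eqref{half}.
\end{proof}

We now choose a flow for which passing from $s$ to $\sqrt s$ is a shift by one unit of time. Set $s_0:=1$ and $s_n:=\exp(2^{n-1})$ for $n\ge1$. Given a function $f$ that is $1$-Lipschitz for $\log(1+d)$, put $u_{-1}:=f$ and
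$$u_n(x):=\inf_{y\in V}\big(f(y)+e^{-2^n}d(x,y)\big),\qquad\phi_n:=u_{n-1}-u_n\qquad(n\ge0).$$
For $0<\lambda\le1$ and $r\ge0$ one has $\log(1+r)-\lambda r\le\log(1/\lambda)$. Hence
$$f-2^n\le u_n\le u_{n-1}\le f,\qquad\Lip u_n\le e^{-2^n}.$$
It follows that
$$0\le\phi_n\le2^n,\qquad\Lip\phi_n\le2^n/s_n,$$
where for $n=0$ the second bound is a consequence of the first. Since $\Lip u_n\to0$, we also have
\begin{equation}\label{tele}
\sum_{n\ge0}\big(\phi_n(x)-\phi_n(y)\big)=f(x)-f(y).
\end{equation}

Let $f_1,\dots,f_k$ be $1$-Lipschitz for $\log(1+d)$, with associated flows $\phi_{j,n}$, and let $\sum_ja_j^2=1$. The function $g_n:=2^{-n}(a_j\phi_{j,n})_{j=1}^k$ satisfies $\|g_n\|_{(s_n)}\le1$. Let $h_n$ be the lift of $g_n$ given by Proposition \ref{one}. For vertices $x,y$ at distance $r\ge1$,
$$\sum_{n\ge0}2^n|h_n(\eps,x)-h_n(\eps,y)|\le2K\sum_{n\ge0}2^n\min\Big(1,\frac r{\sqrt{s_n}}\Big).$$

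Let $N\ge2$ be the least integer with $2^{N-2}\ge\log r$. Then $2^N\le\max(4,8\log r)\le8\log(1+r)$. The terms with $n\le N$ contribute at most $2^{N+1}$ to the last sum. For $n=N+l$ with $l\ge1$ we have $r/\sqrt{s_n}\le e^{1-2^l}$. Since $\sum_{l\ge1}2^le^{1-2^l}<1$, these terms contribute at most $2^N$. The right-hand side is therefore at most $48K\log(1+r)$.

Fix $o\in V$. We have shown that the series
$$h(\eps,x):=\sum_{n\ge0}2^n\big(h_n(\eps,x)-h_n(\eps,o)\big)$$
converges absolutely, and that its sum is $48K$-Lipschitz in $x$ for $\log(1+d)$. By \eqref{tele} it obeys \eqref{lift}. This proves Theorem \ref{graph}.

\section{Sharpness}\label{sharp-sec}

Finally, we prove Theorem \ref{sharp}. Let $X$ have cotype $q$ with constant $C$, and let $F\colon c_0\to X$ be an embedding as in (a) or (b). Put
$$\omega(t):=\sup_{\|x-y\|\le t}\|F(x)-F(y)\|,\qquad\beta(t):=\inf_{\|x-y\|=t}\|F(x)-F(y)\|.$$
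In both cases $\omega(t)\to0$ as $t\to0$, and $\beta(1)>0$. Fix $r>0$ so small that
$$c:=\beta(1)-2\omega(r)>0.$$

Let $\eta$ be a probability density supported in $[-r,r]$ that is the square of a smooth function. Then $I:=\int_{\{\eta>0\}}(\eta')^2/\eta$ is finite. Restrict $F$ to $\R^k\subset c_0$, and set
$$\Phi(y):=\prod_{j=1}^k\eta(y_j),\qquad\tilde F:=F*\Phi.$$
The function $\tilde F$ is smooth, and $\|\tilde F-F\|\le\omega(r)$ everywhere. Hence $\|\tilde F(x+e_j)-\tilde F(x)\|\ge c$ for all $x$ and $j$. Integrating along coordinate segments gives
$$\int_{[0,1]^k}\|\partial_j\tilde F(x)\|\,dx\ge c.$$
Write $\partial_\eps:=\sum_j\eps_j\partial_j$. We apply \eqref{cotype} to the vectors $\partial_j\tilde F(x)$, integrate in $x$, and use Minkowski's inequality to obtain
\begin{equation}\label{lower}
c\,k^{1/q}\le C\sup_{x,\eps}\|\partial_\eps\tilde F(x)\|.
\end{equation}

To bound the right-hand side, we first estimate the derivatives of $\Phi$. Under the density $\Phi$, the variables $\xi_j:=\eta'(y_j)/\eta(y_j)$ are independent, with mean zero and variance $I$. We have
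$$\partial_\eps\Phi=\Phi\sum_j\eps_j\xi_j,\qquad
\partial_\eps^2\Phi=\sum_j\partial_j^2\Phi+\Phi\Big(\Big(\sum_j\eps_j\xi_j\Big)^2-\sum_j\xi_j^2\Big).$$
Here the products with $\Phi$ are read as zero where $\Phi$ vanishes, which is legitimate because $\eta'=0$ wherever $\eta=0$. So there is a constant $B$, depending only on $\eta$, such that
\begin{equation}\label{kernel}
\|\partial_\eps\Phi\|_{L^1}\le B\sqrt k,\qquad\|\partial_\eps^2\Phi\|_{L^1}\le Bk.
\end{equation}

Fix $x$ and $\eps$, and let $G(t):=\tilde F(x+t\eps)$. The second difference $G(2s)-2G(s)+G(0)$ is equal to
$$\int\big(F(x+s\eps-y)-F(x-y)\big)\big(\Phi(y+s\eps)-\Phi(y)\big)\,dy.$$
By \eqref{kernel}, its norm is at most $B\sqrt k\,s\,\omega(s)$ for $s>0$. We also have
$$G''(t)=\int\big(F(x+t\eps-y)-F(x+t\eps)\big)\,\partial_\eps^2\Phi(y)\,dy,$$
so the same second difference has norm at most $Bk\,s^2\omega(r)$.

The difference quotients $Q(s):=(G(s)-G(0))/s$ tend to $G'(0)=\partial_\eps\tilde F(x)$ as $s\to0$. They satisfy
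$$\|Q(s)\|\le\frac{\omega(s)}s,\qquad Q(2s)-Q(s)=\frac{G(2s)-2G(s)+G(0)}{2s}.$$
Telescoping along $s=2^{-l}t$, we find that for all $0<t\le r$,
\begin{equation}\label{upper}
\|\partial_\eps\tilde F(x)\|\le\frac{\omega(t)}t+\frac B2\sum_{l\ge1}\min\big(\sqrt k\,\omega(2^{-l}t),\ k\,\omega(r)2^{-l}t\big).
\end{equation}

In case (a) we have $\omega(t)=O(t^\alpha)$. For large $k$, take $t=k^{-1/2}$ and use the first entry of each minimum. The right-hand side of \eqref{upper} is then $O(k^{(1-\alpha)/2})$. Comparing with \eqref{lower} as $k\to\infty$ gives $\frac1q\le\frac{1-\alpha}2$.

In case (b), suppose that $q=2$. Fix $\tau>0$, take $t=\tau k^{-1/2}$ for large $k$, and use the second entry of each minimum. Then \eqref{lower} and \eqref{upper} give
$$\frac cC\le\frac{\omega(\tau k^{-1/2})}\tau+\frac B2\omega(r)\tau.$$
Letting $k\to\infty$ and then $\tau\to0$ contradicts $c>0$. Both parts of Theorem \ref{sharp} follow.

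\end{document}
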